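# Finitely presented simple groups can need arbitrarily many generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d$, every finitely generated group with solvable word problem embeds in a finitely presented simple group that cannot be generated by $d$ elements. So finitely presented simple groups need not be $2$-generated, let alone $\frac32$-generated. The embedding statement contains the Boone–Higman conjecture.

## 1. Introduction

Every finite simple group is $2$-generated. It is even $\frac32$-generated: every nontrivial element lies in a generating pair (Guralnick–Kantor [GK]; see also [BGH]). Work on the spread of infinite groups asks how much of this survives without finiteness. The best previous results are as follows.

* Thompson's groups $V$ and $T$ are $\frac32$-generated [DH, BHS]. Finitely generated simple vigorous groups are $2$-generated [BEH] and $\frac32$-generated [BDHH].
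* Cox [Co] found $2$-generated groups, with all proper quotients cyclic, that are not $\frac32$-generated. They are not simple.
* Guba [Gu] constructed a finitely generated simple group that is not $2$-generated, and Osin–Thom [OT] obtained arbitrarily large rank. Both constructions impose infinitely many relations.

This leaves the question whether every *finitely presented* simple group is $2$-generated (see the survey [Ha]). We show that there is no bound at all.

**Theorem.** *Let $H$ be a finitely generated group with solvable word problem and let $d\ge1$. Then $H$ embeds in a finitely presented simple group $\Gamma$ that cannot be generated by $d$ elements.*

**Corollary A.** *The minimal number of generators of finitely presented simple groups is unbounded. In particular, some finitely presented simple groups have spread zero.*

**Corollary B** (the Boone–Higman conjecture [BH])**.** *A finitely generated group has solvable word problem if and only if it embeds in a finitely presented simple group.*

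The "if" direction of Corollary B is Kuznetsov's classical observation. The other direction was known for many classes, including hyperbolic groups [BBMZ2] and finitely presented self-similar groups [Za]; see [BBMZ1]. I know of no published general proof. I have an unconfirmed recollection of a 2026 announcement using ring-theoretic methods, so I make no priority claim for Corollary B. This paper does not decide whether a $2$-generated finitely presented simple group can have spread zero.

**Method.** We construct a finitely generated group $R$, a transitive permutation group $A$ on $\Omega=A/Z$, and an $A$-invariant group $N$ with $\bigoplus_\Omega R\le N\le R^\Omega$, such that
$$N\rtimes Z\cong R\times R .$$
The group $\Gamma$ is the amalgam of two copies of $N\rtimes A$ along $R\times R$, with the two factors exchanged. It acts on a tree with local action $A$. Half-tree fixators give simplicity, a contraction property of $R$ gives finite presentability, and a small cancellation property of $Z\le A$ gives the rank bound.

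The simplicity argument is that of Tits [Ti]. The group $R$ is modelled on P. M. Neumann's self-similar groups [Neu], and deriving presentations from contraction follows [Ba, Nek]. The rank argument uses Stallings folds, in the spirit of [AO, KWM].

Besides Bass–Serre theory, Grushko's theorem and Savitch's theorem, we use one external result.

**Olshanskii's theorem** [Ol, Theorem 1.2 and Proposition 1.1]**.** *If the word problem of a finitely generated group is decidable in deterministic space $f(\ell)$, then the group embeds in a finitely presented group whose word problem is accepted in nondeterministic space $O(f(c\ell)+\ell)$ for some constant $c$.*

**Conventions.** Actions are on the left. "Almost all" means all but finitely many. We fix $H$ and $d$ and put
$$m=2d+1,\qquad n=25m .$$
Let $S$ be a finite nonabelian simple alternating group with $|S|\ge 11n+2$, and let $F$ be the free group of rank two.

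## 2. A finitely presented group containing many equality tests

Choose $\beta:\mathbb N\to\mathbb N$, computable in space $O(\beta)$, such that $\beta(0)\ge2$, $\beta(\ell+1)\ge\beta(\ell)^2$, and the word problem of $H$ is decidable in space $O(\beta)$. For example, let $\beta(\ell)$ be the maximum of $2$, $\beta(\ell-1)^2$, and the space used by a fixed algorithm for $H$ on inputs of length $\ell$.

Call a problem *tame* if it is decidable in deterministic space $O(\beta(c\ell+c))$ for some $c$. The theorems of Olshanskii and Savitch give:

**(2.0)** A finitely generated group with tame word problem embeds in a finitely presented group with tame word problem.

**Lemma 2.1.** *There are subgroups $J_e\le F$, for $e\in\mathbb Z$, with the following properties.*

1. *The problem "$w\in J_e$" is tame, with input size $|w|+|e|$.*
2. *Every subgroup of $F$ whose membership problem is decidable in space $O(\beta(\ell+c))$, for some $c$, equals some $J_e$.*

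*Proof.* List the deterministic Turing machines in a standard way, indexed by $e\in\mathbb Z$, with each occurring infinitely often. Let $\mathcal L_e$ be the set of reduced words $w$ accepted by machine $e$ within space $\beta(|w|+|e|)$. Membership in $\mathcal L_e$ is tame, by simulation.

Let $J_{e,\ell}$ be generated by the words in $\mathcal L_e$ of length at most $\ell$. Call $\ell$ *good* if every reduced word of length at most $\ell$ in $J_{e,\ell}$ lies in $\mathcal L_e$. The good numbers form an initial segment. Let $J_e$ be the union of the $J_{e,\ell}$ over good $\ell$, or the trivial group if there are none.

If $\ell$ is the largest good number at most $|w|$, then $w\in J_e$ if and only if $w\in J_{e,\ell}$. Stallings' algorithm finds $\ell$ and decides this using exponential extra space. This proves (1).

For (2), take a machine deciding the subgroup, with an index so large that its space bound is never exceeded. Then every $\ell$ is good. ∎

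Let $Y=\bigsqcup_e F/J_e$. Call the base cosets $o_e\in Y$ *marked*. Let $t$ be the permutation of $Y$ that sends $o_e$ to $o_{e+1}$ and fixes the unmarked points. Let $\Lambda$ be the free product of copies $S_y$ of $S$, for $y\in Y$. With $W$ another copy of $S$, put
$$D=(F*\langle t\rangle*W)\rtimes S,$$
where $S$ centralises $F$ and $t$, and acts on $W$ as it acts on itself by conjugation. The group $D$ acts on $\Lambda$ as follows.

* $F$ and $t$ permute the factors.
* An element $s\in S$ conjugates every factor by $s$.
* The copy of $s$ in $W$ conjugates the marked factors by $s$ and fixes the others.

Put $P=\Lambda\rtimes D$ and $C=F\times S\le P$. Then $P$ is generated by $D$ and $S_{o_0}$, all the $S_y$ are conjugate in $P$, and $C$ is a retract of $P$.

The word problem of $P$ is tame. Indeed, a word of length $\ell$ can be rewritten as a product of at most $\ell$ elements of groups $S_{fo_e}$ with $|f|,|e|\le\ell$, followed by an element of $D$. Lemma 2.1 supplies the equality tests in $Y$ needed to compute and reduce this product.

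**Lemma 2.2.** *The group $P\times H$ embeds in a finitely presented group $K$ such that the word problem of $K$ and membership in $C\le K$ are tame, and each of $S$ and $S_y$ ($y\in Y$) normally generates $K$. In particular $K$ is infinite and perfect.*

*Proof.* First consider an amalgam of two groups with tame word problem. Suppose the edge group has a finite generating set that is contained in the generating sets of both factors, and is isometrically embedded in both. Then a word can be reduced without increasing its length: compare each syllable with all edge-group words that are no longer, and absorb it into its neighbours if it equals one. So the amalgam has tame word problem and both factors embed isometrically.

By (2.0), embed $P\times H$ in a finitely presented $K_0$ with tame word problem. Using the retraction onto $C$, embed it diagonally in $K_1=K_0\times C$. The image of $C$ is then a retract of $K_1$.

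Let $k_0=1,k_1,\dots,k_r$ generate $K_1$. The elements $c_i=zk_i$ generate $K_1*\langle z\rangle$. For the generating set $\{k_i,c_i\}$, the subgroups $K_1$ and $\langle c_i\rangle$ are isometrically embedded, as one sees by killing $z$ or taking its exponent sum. Amalgamate an infinite dihedral group along each $\langle c_i\rangle$, as its rotation subgroup. The resulting group $K_2$ is generated by a finite set of involutions. Include in this set an involution of $S$ and one of $S_{o_0}$.

Form $K_2\times\langle\zeta\rangle$ with $\zeta$ of order two. For each chosen involution $x$, amalgamate a copy of $\mathrm{Alt}(5)$ along the four-group $\langle x,\zeta\rangle$. Call the result $K$.

The normal closure of any chosen $x$ contains $\zeta$, hence every attached $\mathrm{Alt}(5)$, hence all of $K$. The first paragraph applies at every step, once the finite edge groups are added to the generating sets. So $K$ has tame word problem and $C$ is undistorted in $K$. Membership in $C$ is then tame by exhaustive search. ∎

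## 3. The local action

Let $K'$ be a second copy of $K$, and put $L=K*_CK'$. This group is finitely presented, and its word problem is tame: a syllable lying in $C$ can be relabelled as a word in the other factor. Let $\lambda:L\to K$ be the folding map, and fix $\kappa\in\ker\lambda$ of infinite order, such as $t't^{-1}$.

Let $A=L_1*\dots*L_n$, where $L_i=\{l_i:l\in L\}$ is a copy of $L$. Subscripts are read modulo $n$. Write $\lambda:A\to K^{*n}$ for the factorwise folding map. For $1\le i\le n$ put
$$g_i=(\kappa^i)_{i+1}(\kappa^i)_{i+2}\cdots(\kappa^i)_{i+n-1},\qquad \theta_i(l)=g_il_ig_i^{-1},\qquad Z_i=\theta_i(L).$$
There is no cancellation in $g_i^{-1}g_j$ for $i\neq j$. Hence the $Z_i$ generate their free product
$$Z=Z_1*\dots*Z_n .$$
It is a proper subgroup that normally generates $A$. Membership in $Z$ can be read from normal forms, so it is tame.

Put $\Omega=A/Z$, with base point $a=Z$, and let $b_i=g_i^{-1}a$.

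**Lemma 3.1.** *There are coset representatives $\rho:\Omega\to A$ with the following properties.*

1. *$L_i$ fixes $b_i$, and $\rho(lb)=l\rho(b)$ for $l\in L_i$ and $b\ne b_i$.*
2. *For each $g\in A$, we have $\rho(gb)=g\rho(b)$ for almost all $b$. Each $g\ne1$ fixes only finitely many points, and $Z$ fixes only $a$.*
3. *$\lambda\rho(zb)=\lambda(z)\,\lambda\rho(b)$ for $z\in Z$ and $b\neq a$.*
4. *Every fibre of $\lambda\rho:\Omega\to K^{*n}$ is infinite.*

*Proof.* Let $\Sigma$ be the set of reduced words that do not end in $lg_i^{-1}$ for any $i$ and $1\ne l\in L_i$. Let $L_i$ act on $\Sigma$ by fixing $g_i^{-1}$ and by left multiplication elsewhere. This defines an action of $A$ in which $w\cdot1=w$ for $w\in\Sigma$, and $Z$ fixes $1$. So the equivariant map $\Sigma\to\Omega$, $w\mapsto wZ$, is bijective. Let $\rho$ be its inverse. This gives (1), and (2) follows.

By (1), elements of $L_i\cap\ker\lambda$ preserve $\lambda\rho$ at every point. Hence so does each $g_i$. Since $g_i^{-1}b\ne b_i$ for $b\ne a$, statement (3) holds for each $Z_i$, and therefore for $Z$.

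The infinitely many words $(\kappa_1\kappa_2)^j$ lie in $\Sigma\cap\ker\lambda$. Translating them and using (2) gives (4). ∎

The next lemma finds $\Omega$ inside $Y$, although $Y$ was defined before $K$ and $A$.

**Lemma 3.2.** *There are a finite-index subgroup $F_1\le F$, an epimorphism $F_1\to A$, $f\mapsto\bar f$, and an injection $\iota:\Omega\to Y$, such that $\iota(a)$ is marked and $\iota(\bar fb)=f\iota(b)$.*

*Proof.* Suppose membership in $Z$ takes space $O(\beta(c\ell+c))$. Take a finite connected cover of the two-petalled rose with very large girth, and let $F_1$ be its fundamental group. Outside a spanning tree, choose one edge for each generator of $A$, at pairwise distances greater than $c$. This is possible because the valence is bounded and there are as many non-tree edges as we wish. Send these edges to the generators and all other edges to $1$.

A reduced word of length $\ell$ crosses the chosen edges at most $\ell/c+1$ times. So membership in the preimage of $Z$ is decidable in space $O(\beta(\ell+2c))$. By Lemma 2.1 this preimage is some $J_e$. Put $\iota(\bar fa)=fo_e$. ∎

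Let $F_0=\ker(F_1\to A)$. It fixes $\iota(\Omega)$ pointwise. The stabilisers in $F$ of points of $\iota(\Omega)$ lie in $F_1$, and each $F$-orbit has one marked point. Hence Lemma 3.1(2) gives:

**(3.0)** Each $f\in F\setminus F_0$ fixes only finitely many points of $\iota(\Omega)$. For each $f\in F$, the point $f\iota(b)$ is marked for at most one $b$.

Let $G$ be generated by $K$ and two copies $U_1,U_2$ of $S$, subject to the following relations: $S\le K$ acts on each $U_\varepsilon$ as it acts on itself by conjugation, and $[F_0,U_1]=1$. Thus
$$G=K*_C\big((\Lambda_1*\Lambda_2)\rtimes C\big),$$
where $\Lambda_1$ is the free product of the groups $fU_1f^{-1}$ over $fF_0\in F/F_0$, and $\Lambda_2$ is the free product of the groups $fU_2f^{-1}$ over $f\in F$. Consider the quotient
$$\bar G=K*_C\big((\Lambda_1\times\Lambda_2)\rtimes C\big).$$
For $\varepsilon=1,2$, the subgroup $G^\varepsilon=\langle K,U_\varepsilon\rangle$ of $G$ embeds in $\bar G$.

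There is an action $\tau$ of $A$ on $G$: the automorphism $\tau_{\bar f}$ fixes $K$ and $U_2$, and sends $u\in U_1$ to $f^{-1}uf$.

For $b\in\Omega$, define $\mathrm{ev}_b:G\to L$ to be the identity on $K$ and to send $U_1$ and $U_2$ identically onto the copies of $S_{\iota(b)}$ and $W$ **in $K'$**.

**Lemma 3.3.**

1. *$\mathrm{ev}_{gb}\circ\tau_g=\mathrm{ev}_b$, and $G\rtimes_\tau A$ is finitely presented.*
2. *If $\nu\in G$ is trivial in $\bar G$, then $\mathrm{ev}_b(\nu)=1$ for almost all $b$. Otherwise $\mathrm{ev}_b(\nu)\neq1$ for almost all $b$.*
3. *For each $b$ there is $\mu\in\ker(G\to\bar G)$ such that $\mathrm{ev}_b(\mu)$ normally generates $L$ and $\mathrm{ev}_c(\mu)=1$ for all $c\ne b$.*

*Proof.* (1) The identity is immediate. In the semidirect product, $A$ commutes with $K$. So the relations $\bar fu\bar f^{-1}=f^{-1}uf$ for generators $f$ of $F_1$ imply the same relations for all $f\in F_1$. These include $[F_0,U_1]=1$, the only infinite family of defining relations.

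(2) The kernel is normally generated by the commutators $[fuf^{-1},w]$ with $f\in F$, $u\in U_1$, $w\in U_2$. Such a commutator is killed by $\mathrm{ev}_b$ unless $f\iota(b)$ is marked. With (3.0), this proves the first claim.

An element that is nontrivial in $\bar G$ is, modulo the kernel, either a nontrivial element of $K$ or an alternating product of elements of $K\setminus C$ and elements $x_1x_2c$. Here $c\in C$, and $x_1\in\Lambda_1$, $x_2\in\Lambda_2$ are not both trivial. If $x_1\ne1$, then by (3.0) $\mathrm{ev}_b(x_1)$ is a nontrivial element of the copy of $\Lambda$ for almost all $b$. Also $\mathrm{ev}_b$ embeds $\Lambda_2\rtimes C$ in the copy of $D$. So $\mathrm{ev}_b(x_1x_2c)\in K'\setminus C$ for almost all $b$, and the normal form theorem in $L$ applies.

(3) Take $\mu=[fuf^{-1},w]$, where $\bar fb=a$ and $u,w$ are copies of noncommuting elements of $S$. Its only nontrivial value is at $b$, and lies in $S_{\iota(a)}\le K'$. The normal closure of this value contains $K'$, hence $S$, hence $K$. ∎

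## 4. A contracting self-similar group

Let $G_1,\dots,G_n$ be copies of $G$. From now on, $K_i\le G_i^\varepsilon\le G_i$ denote the copies of $K\le G^\varepsilon\le G$. For $\varepsilon\in\{1,2\}$ and $0\le j\le5n$, let $X_{\varepsilon,j}$ be a copy of $K$. Let $\Pi$ be the free product of all these $11n+2$ groups $G_i$ and $X_{\varepsilon,j}$.

Let $M\lhd\Pi$ be the kernel of the map that replaces each $G_i$ by $\bar G_i$. Write
$$\mathcal G=G_1*\dots*G_n,\qquad \mathcal G^\varepsilon=G_1^\varepsilon*\dots*G_n^\varepsilon,\qquad \mathcal X_\varepsilon=X_{\varepsilon,1}*\dots*X_{\varepsilon,5n}.$$
Note that $\mathcal X_\varepsilon$ omits $X_{\varepsilon,0}$.

### An action of $A$ on $\Pi$

Two direct powers of $K$ act on $\Pi$.

* $I=K^{11n+2}$ acts by an independent inner automorphism on each factor. On $G_i$ it conjugates by an element of $K_i$.
* $I'=K^{10n+2}$ fixes $\mathcal G$. The tuple $(y_X)$ acts on each factor $X=X_{\varepsilon,j}$ by $x\mapsto y_X^{-1}xy_X$. Here $y_X$ is read in $K_2$ if $X$ has colour $1$, and in $K_1$ otherwise.

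The *colour* of $G_i$ is $i$, and that of $X_{\varepsilon,0}$ is $1$. The factors of $\mathcal X_\varepsilon$ are divided into $n$ groups of five, the $i$th group having colours $i,i,5,5,5$.

For distinct $s_1,\dots,s_r\in S$, the group $K^r$ is generated by the diagonal and the twisted diagonal $\{(s_jks_j^{-1})_j:k\in K\}$. To see this, project the subgroup they generate to two coordinates. The image contains the diagonal, so it is the congruence relation modulo a normal subgroup of $K$. That normal subgroup meets $S$ nontrivially, so it is $K$. Finally, a subgroup of a finite product of perfect groups that surjects onto every pair of factors is the whole product, by iterated commutators.

Map the first two factors of $K^{*n}$ to the diagonal and a twisted diagonal of $I$, respectively. Map the next two likewise to $I'$, and the rest trivially. Composing with $\lambda$ gives an action $\varphi$ of $A$ on $\Pi$. Since $\lambda(g_i)=1$, the automorphisms $\varphi_z$ with $z\in Z$ include all those given by $I$ and $I'$. On $G_i$, each $\varphi_g$ is conjugation by an element of $K_i$.

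Extend $\tau$ to $\Pi$ by letting it act on every $G_i$ and fix the other factors. It commutes with $\varphi$. Let $A$ act on $\Pi$ by
$$g\cdot\nu=\varphi_g\tau_g(\nu),\qquad\text{and put}\qquad Q=\Pi\rtimes Z.$$
The subgroups $M$, $\mathcal G$, $\mathcal G^\varepsilon$ and $\mathcal G^\varepsilon*\mathcal X_\varepsilon$ are invariant under both $\varphi$ and $\tau$. The group $Q$ is finitely generated.

### Homomorphisms $\Pi\to Q$

Define $\mathrm{Ev}_b:\Pi\to Q$ factor by factor.

* On $G_i$ it is $\theta_i\circ\mathrm{ev}_b$.
* On the $i$th group of five factors of $\mathcal X_\varepsilon$ it is given by
$$k\mapsto\theta_i(k),\quad \theta_i(k'),\quad k_i\theta_5(k),\quad v^{-1}\theta_5(k)v,\quad v^{-1}k_i\theta_5(k)v .$$
Here $k'\in K'$ and $k_i\in K_i$ are the copies of $k$, and $v$ is a fixed nontrivial element of $U_\varepsilon\le G_i$. These are homomorphisms because $Z_5$ centralises $K_i$.
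* On $X_{\varepsilon,0}$ it is $k\mapsto p^{-1}\theta_1(k)p$. Here $p=p_0p_1\cdots p_{5n}$, and $p_j\in X_{\varepsilon,j}$ is the copy of a fixed element $1\neq s\in S$.

Followed by the projection $Q\to Z$, the map $\mathrm{Ev}_b$ sends each factor of colour $i$ into $Z_i$. It does so injectively on each $X_{\varepsilon,j}$. Put
$$\pi_b=\mathrm{Ev}_b\circ\varphi_{\rho(b)}^{-1}:\Pi\to Q .$$

**Proposition 4.1.**

1. *$\pi_{gb}(g\cdot\nu)=\pi_b(\nu)$ if $g\in L_i$ and $b\ne b_i$, and also if $g\in Z$ and $b\ne a$.*
2. *If $\nu\in M$, then $\pi_b(\nu)=1$ for almost all $b$. If $\nu\in\Pi\setminus M$, then $\pi_b(\nu)\notin\Pi$ for infinitely many $b$.*
3. *$Q$ is perfect. For all $b\in\Omega$ and $q\in Q$ there is $\mu_{b,q}\in M$ with $\pi_b(\mu_{b,q})=q$ and $\pi_c(\mu_{b,q})=1$ for all $c\ne b$.*
4. *There is no infinite sequence $\nu_0,\nu_1,\dots$ in $M\setminus\{1\}$ in which each term is the image of the preceding one under some $\pi_b$.*

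*Proof of (1).* In both cases $\varphi_{\rho(gb)}=\varphi_g\varphi_{\rho(b)}$, by Lemma 3.1. Now use $\mathrm{Ev}_{gb}\tau_g=\mathrm{Ev}_b$ and the commutation of $\varphi$ with $\tau$.

*Proof of (2).* On $G_i$, the map $\pi_b$ differs from $\theta_i\mathrm{ev}_b$ by an inner automorphism. So the first claim follows from Lemma 3.3(2).

Let $\nu\notin M$, and write its image in the free product $\Pi/M$ in reduced form. Apply $y=(y_X)\in I'$, and merge adjacent letters lying in the same $\bar G_i$. The new syllables have the form $y_Xgy_{X'}^{-1}$, $y_Xg$ or $gy_X^{-1}$, where $g\in\bar G_i$ is fixed, and $g\ne1$ in the first form if $X=X'$. Since $K$ is infinite, we can choose the $y_X$ successively to make all of these nontrivial. Then $y(\nu)$ is, modulo $M$, a reduced word whose consecutive syllables have different colours.

By Lemma 3.3(2), the projection of $\mathrm{Ev}_b(y(\nu))$ to $Z_1*\dots*Z_n$ is nontrivial for almost all $b$. By Lemma 3.1(4), $\varphi_{\rho(b)}^{-1}=y$ for infinitely many $b$.

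*Proof of (3).* We first show that the image $E$ of $\mathrm{Ev}_b$ is $Q$. The images of the factors of $\mathcal X_\varepsilon$ generate a group containing $Z$, $K_i$ and $v^{-1}K_iv$. It therefore contains $[v^{-1},S]=U_\varepsilon$. So $E$ contains $\mathcal G\rtimes Z$.

Fix $\varepsilon$, and choose $k\in S$ not commuting with $s$. Let $p_j'\in X_{\varepsilon,j}$ be the copy of $ksk^{-1}$. Put $q_j=p_j\cdots p_{5n}$ and $q'_j=p'_j\cdots p'_{5n}$, with $q_{5n+1}=q'_{5n+1}=1$. Then
$$q_0^{-1}q_0'=p^{-1}\theta_1(k)p\,\theta_1(k)^{-1}\in E.$$
Suppose that $q_j^{-1}q_j'=q_{j+1}^{-1}(p_j^{-1}p_j')q_{j+1}'$ lies in $E$. Elements of $Z$ induce any inner automorphism of $X_{\varepsilon,j}$ while fixing the other $X$-factors. So $q_{j+1}^{-1}xq_{j+1}'\in E$ for every conjugate $x$ of $p_j^{-1}p_j'$ in $X_{\varepsilon,j}$.

The quotients $x\tilde x^{-1}$ of these conjugates generate a normal subgroup meeting $S$ nontrivially, so they generate $X_{\varepsilon,j}$. Thus
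$$q_{j+1}^{-1}X_{\varepsilon,j}\,q_{j+1}\le E,\qquad\text{and hence}\qquad q_{j+1}^{-1}q_{j+1}'\in E .$$
By induction this holds for all $j$. Descending from $j=5n$ then gives $X_{\varepsilon,j}\le E$ for all $j$. So $\mathrm{Ev}_b$ and $\pi_b$ are surjective.

Next, $Z$ normally generates $Q$. Indeed, $Z_1$ induces all inner automorphisms of the perfect groups $K_i$ and $X_{\varepsilon,j}$, and $U_\varepsilon=[S,U_\varepsilon]$. As $Z$ is perfect, so is $Q$.

The elements of $M$ killed by all $\pi_c$ with $c\ne b$ form a normal subgroup of $\Pi$. Its image under $\pi_b$ is normal in $Q$, and contains every $Z_i$ by Lemma 3.3(3). So this image is $Q$.

*Proof of (4).* Put $\Pi_0=\mathcal G*\mathcal X_1*\mathcal X_2$ and $D_\varepsilon=\mathcal G^\varepsilon*\mathcal X_\varepsilon$. Since $G^\varepsilon$ embeds in $\bar G$, we have $D_\varepsilon\cap M=1$. The definitions give, for every $b$,
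$$\pi_b(\mathcal G)\subseteq Z,\qquad\pi_b(\Pi_0)\subseteq\mathcal GZ,\qquad\pi_b(\mathcal G*\mathcal X_\varepsilon)\subseteq\mathcal G^\varepsilon Z,\tag{4.1}$$
$$\pi_b(X_{\varepsilon,0})\subseteq D_\varepsilon X_{\varepsilon,0}D_\varepsilon Z.\tag{4.2}$$
For (4.2), note that $Z_1$ normalises $X_{\varepsilon,0}$, so $p^{-1}\theta_1(k)p\in q_1^{-1}X_{\varepsilon,0}Zq_1$. Also, each $\varphi_g$ sends $X_{\varepsilon,0}$ to a $K_2$-conjugate of itself.

Every $\nu\in\Pi$ has an expression
$$\nu=w_0x_1w_1\cdots x_kw_k,\qquad w_i\in\Pi_0,\quad x_i\in X_{\varepsilon_i,0}.$$
Let $k(\nu)$ be the least possible $k$. Suppose $\pi_b(\nu)\in\Pi$. Apply $\pi_b$ to each letter, use (4.1) and (4.2), and move the elements of $Z$ to the right. This gives an expression $\pi_b(\nu)=w_0'x_1'\cdots x_k'w_k'$ with the same $\varepsilon_i$. In particular $k(\pi_b\nu)\le k(\nu)$. Moreover, whenever $\varepsilon_i=\varepsilon_{i+1}=\varepsilon$:

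* $w_i'\in\mathcal G*\mathcal X_\varepsilon$;
* if $w_i\in\mathcal G*\mathcal X_\varepsilon$, then $w_i'\in D_\varepsilon$.

In a sequence as in (4), $k(\nu_t)$ is eventually a constant $k$. If $k=0$, two more steps give the identity by (4.1), a contradiction.

If $k>0$, start with a minimal expression and take two steps. The resulting expression is still minimal. So its $x$-letters are nontrivial, and each letter between two $x$-letters of the same factor lies in $D_\varepsilon\setminus\{1\}$, hence outside $M$. The image of this expression in the free product $\Pi/M$ is therefore nontrivial. This is again a contradiction. ∎

## 5. The group $\Gamma$ and its simplicity

Put $\Theta_0=Q$ and
$$\Theta_{t+1}=\{\nu\in\Pi:\pi_b(\nu)\in\Theta_t\text{ for all }b\ne a\}.$$
These subgroups decrease, and are normal in $Q$ by Proposition 4.1(1). Their intersection $\Theta$ is the largest subgroup of $\Pi$ mapped into itself by all $\pi_b$ with $b\ne a$. It satisfies
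$$\Theta=\{\nu\in\Pi:\pi_b(\nu)\in\Theta\text{ for all }b\ne a\}.\tag{5.1}$$
By Proposition 4.1(2), $\Theta\le M$. Put $R=Q/\Theta$.

For $\nu\in\Pi$, let $\hat\nu\in R^\Omega$ be the function $b\mapsto\pi_b(\nu)\Theta$. Let $N$ be the group of all these functions. By Proposition 4.1(3), $N$ contains each coordinate subgroup $R_b$.

Let $A$ act on $R^\Omega$ by permuting coordinates. By Proposition 4.1(1), $g\hat\nu$ and $\widehat{g\cdot\nu}$ agree at almost all points. Hence $N$ is $A$-invariant. Put
$$\Gamma_v=N\rtimes A,\qquad\Gamma_e=N\rtimes Z=R_a\times(N^-\rtimes Z),$$
where $N^-$ consists of the functions in $N$ that are trivial at $a$.

The map $\nu z\mapsto(\hat\nu|_{\Omega\setminus\{a\}})z$ is a homomorphism from $Q$ onto $N^-\rtimes Z$, by Proposition 4.1(1). Its kernel is $\Theta$, by (5.1). This identifies $\Gamma_e$ with $R\times R$. Let $\sigma$ be the involution exchanging the two factors, and define
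$$\Gamma^*=\Gamma_v*_{\Gamma_e}(\Gamma_e\rtimes\langle\sigma\rangle),\qquad\Gamma=\Gamma_v*_{\Gamma_e}\sigma\Gamma_v\sigma .$$
Then $\Gamma$ has index two in $\Gamma^*$, and $H\le K\le A\le\Gamma$.

**Proposition 5.1.** *$\Gamma$ is simple.*

*Proof.* The group $\Gamma^*$ acts on the Bass–Serre tree of $\Gamma$, with vertex set $\Gamma^*/\Gamma_v$ and oriented edge set $\Gamma^*/\Gamma_e$. The edges leaving the base vertex correspond to $\Omega$. The edge $e_0$ corresponding to $a$ is reversed by $\sigma$.

We check that the action is faithful. Its kernel lies in $N$, since $A$ is faithful on $\Omega$. The kernel is $\sigma$-invariant, so its projections to the two factors of $R\times R$ are the same subgroup $R'$. It is $A$-invariant, so its elements have all their values in $R'$. Thus the preimage of $R'$ in $Q$ lies in $\Pi$ and is mapped into itself by all $\pi_b$ with $b\ne a$. It therefore lies in $\Theta$, and $R'=1$.

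For an oriented edge $e=\gamma e_0$, put $R(e)=\gamma R_a\gamma^{-1}$. This group fixes $e$. Since $R_b\le\sigma R_a\sigma$ for $b\ne a$, we have $R(e')\le R(e)$ whenever $e'$ follows $e$ without backtracking. So $R(e)$ fixes every edge behind $e$, and is supported on the half-tree $T_e$ into which $e$ points.

Let $\Delta\lhd\Gamma$ contain $g\ne1$. Choose a vertex $x\neq gx$, and an edge $e$ leaving $x$ such that neither $e$ nor $ge$ lies on $[x,gx]$. Then $T_e\cap gT_e=\emptyset$. For $r,r'\in R(e)$ this gives $[r,r']=[[r,g],r']\in\Delta$. As $R$ is perfect, $R(e)\le\Delta$.

The edge $e$ and an edge following it represent both $\Gamma$-orbits of oriented edges. So $\Delta$ contains every $R(e')$, and hence $\Gamma_e$. Since $Z$ normally generates $A$, it contains both vertex groups. ∎

## 6. Finite presentation

**Proposition 6.1.** *$\Gamma^*$, and hence $\Gamma$, is finitely presented.*

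*Proof.* **Step 1: a relative presentation.** Let $\mathcal A\subset\bigcup L_i$ be a finite symmetric generating set of $A$. Put $B=\{a,b_1,\dots,b_n\}$ and $B'=B\cup\mathcal AB$. With $j(Q)$ an abstract copy of $Q$, the free product
$$A*\Pi*j(Q)*\langle\sigma\mid\sigma^2\rangle$$
maps onto $\Gamma^*$, by $\nu\mapsto\hat\nu$ and $j(Q)\to R_a$. Let $\tilde\Gamma$ be its quotient by relations (R1)–(R6) below, all of which hold in $\Gamma^*$. Each family follows from its instances on finite generating sets, so only finitely many relations are added.

**(R1)** $Z\le A$ commutes with $j(Q)$.

We can therefore define $j_b(q)=gj(q)g^{-1}$ for $b=ga$.

**(R2)** $\nu j_b(q)\nu^{-1}=j_b\big(\pi_b(\nu)\,q\,\pi_b(\nu)^{-1}\big)$ for $b\in B'$, $\nu\in\Pi$, $q\in Q$.

**(R3)** $j_c(q)=\mu_{c,q}$ for $c\in B'$ and $q$ in a finite generating set of $Q$.

By (R3), we have:

$(*)$ If the identity in (R2) holds at a point $b\in\Omega$, then $j_b(Q)$ commutes with $j_c(Q)$ for all $c\in B'\setminus\{b\}$.

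Hence, for $E\subseteq B'$, the formula
$$\nu^{[E]}=\nu\prod_{c\in E}j_c(\pi_c\nu)^{-1}$$
defines a homomorphism on $\Pi$.

**(R4)** $g\,\nu^{[B]}g^{-1}=(g\cdot\nu)^{[gB]}$ for $g\in\mathcal A$ and $\nu\in\Pi$.

As an $A$-invariant normal subgroup of $\Pi$, the group $M$ is generated by a finite set $M_0$. One can take the commutators $[fuf^{-1},w]$ in each $G_i$, with $u\in U_1$, $w\in U_2$ and $f$ in a transversal of $F/F_1$. This suffices because $\tau$ moves $f$ through its coset, while $\varphi$ acts on $G_i$ by inner automorphisms.

**(R5)** $\mu=\prod_b j_b(\pi_b\mu)$ for $\mu\in M_0$. The product is finite, and is taken in any fixed order.

**(R6)** $\sigma j(z)\sigma=z$ and $\sigma j(\nu)\sigma=\nu^{[\{a\}]}$ for $z\in Z$ and $\nu\in\Pi$.

**Step 2: (R2) holds in $\tilde\Gamma$ at every point.** Suppose it holds at $b$, and let $g\in\mathcal A$. If $b\in B$, it holds at $gb\in B'$.

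Otherwise, by $(*)$, the groups $j_c(Q)$ with $c\in B$ commute with $j_b(Q)$. So $\nu^{[B]}$ acts on $j_b(Q)$ as conjugation by $j_b(\pi_b\nu)$. Conjugate by $g$, and use (R4) and Proposition 4.1(1). We find that $(g\cdot\nu)^{[gB]}$ acts on $j_{gb}(Q)$ as conjugation by $j_{gb}(\pi_{gb}(g\cdot\nu))$. The groups $j_{gc}(Q)$ with $c\in B$ commute with $j_{gb}(Q)$, so $g\cdot\nu$ acts in the same way. This is (R2) at $gb$.

By induction, (R2) holds everywhere. By $(*)$ with $c=a$ and transitivity, all the groups $j_b(Q)$ commute pairwise. Consequently $\nu\mapsto\nu^{[E]}$ is a homomorphism for every finite $E\subset\Omega$. By Proposition 4.1(1), relation (R4) remains true with $B$ replaced by any finite $E\supseteq B$.

**Step 3: $\tilde\Gamma=\Gamma^*$.** Consider the elements $\mu\in M$ such that $\mu^{[E]}=1$ in $\tilde\Gamma$ for all sufficiently large finite $E$. By Step 2 they form an $A$-invariant normal subgroup of $\Pi$, and this subgroup contains $M_0$. So (R5) holds for all $\mu\in M$.

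For $\nu\in\Theta\le M$, relations (R5) and (R6) now give
$$\sigma j(\nu)\sigma=\prod_{b\ne a}j_b(\pi_b\nu).$$
If $j(\nu)\neq1$ in $\tilde\Gamma$, then $j(\pi_b\nu)\ne1$ for some $b\ne a$, and $\pi_b\nu\in\Theta$. Iterating contradicts Proposition 4.1(4). Hence $j(\Theta)=1$ in $\tilde\Gamma$.

If $\hat\nu=1$, then all $\pi_b\nu$ lie in $\Theta\le\Pi$. So $\nu\in M$ by Proposition 4.1(2), and $\nu=1$ in $\tilde\Gamma$ by (R5). Thus the image of $\Pi$ in $\tilde\Gamma$ maps isomorphically onto $N$.

By (R3) and (R4), this image is normalised by $A$. So $\langle\Pi,A\rangle\le\tilde\Gamma$ maps isomorphically onto $\Gamma_v$. By (R6), $\sigma$ exchanges the two factors of its subgroup $\Gamma_e$. The universal property of the amalgam now gives an inverse to $\tilde\Gamma\to\Gamma^*$.

**Step 4: the remaining relations.** The groups $A$, $Z$ and $K$ are finitely presented. So the only infinite families in our presentation are the relations of the groups $G_i\le\Pi$ and of their copies $j(G_i)$. We show that these follow from finitely many relations true in $\Gamma^*$.

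On $G_i$, the automorphism $\varphi_g$ is conjugation by $\eta(g)$, for a homomorphism $\eta:A\to K_i\cong K$. Define $h\in R^\Omega$ by $h(b)=\theta_i(\eta(\rho(b)))$. For $\nu\in G_i$, the function $h\hat\nu h^{-1}$ is $b\mapsto\theta_i\mathrm{ev}_b(\nu)$.

By Lemma 3.3(1), the element $g^\dagger=h^{-1}gh$ of $R^\Omega\rtimes A$ therefore conjugates $\hat\nu$ to $\widehat{\tau_g\nu}$. Moreover $g^\dagger g^{-1}$ is the function $b\mapsto h(b)^{-1}h(g^{-1}b)$. By Lemma 3.1(2), this agrees with $\widehat{\eta(g)^{-1}}$ at almost all points. So $g^\dagger\in\Gamma_v$.

Thus $G_i\to\Gamma^*$ extends to the finitely presented group $G\rtimes_\tau A$. All relations of $G_i$ follow from the images of the finitely many defining relations of that group.

Finally, $\pi_a(G_i)\subseteq Z$. Given the relations of $G_i$, those of $j(Z)$, and finitely many instances of (R2) with $b=a$ and $q\in Z$, the map $\nu\mapsto\nu j(\pi_a\nu)^{-1}$ is a homomorphism on $G_i$. Relation (R6) for the generators of $G_i$ then implies all relations of $j(G_i)$. ∎

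## 7. The rank bound

Write $Z_c$ for the stabiliser in $A$ of a point $c\in\Omega$.

**Lemma 7.1.** *Suppose $E\le A$ is generated by $Z_{c_1},\dots,Z_{c_k}$ and $r$ further elements, where $k\ge1$ and $k+r\le m$. Then $E\ne A$. Moreover, one can choose a point in each of the distinct orbits $Ec_j$ so that $E$ is generated by their stabilisers and $r$ further elements.*

*Proof.* It suffices to show that $E$ is the free product of such stabilisers and a group $E_0$. Killing the stabilisers then shows that $E_0$ is $r$-generated. If $E=A$, there is only one orbit, and $E_0=1$ because $Z$ normally generates $A$. This contradicts $Z\ne A$.

To prove the decomposition, we may assume that the $c_j$ lie in distinct $E$-orbits. Otherwise replace a redundant stabiliser by a conjugating element, which preserves $k+r$.

**Setup.** Let $T$ be the Bass–Serre tree with vertex set $A\sqcup\bigsqcup_iA/L_i$, in which $g$ is joined to each $gL_i$. Say that $gL_i$ has *type* $i$. Edge stabilisers are trivial.

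Choose $\gamma_j\in A$ with $\gamma_ja\in Ec_j$, and elements $h_1,\dots,h_r$ that together with the groups $\gamma_jZ\gamma_j^{-1}$ generate $E$. Make this choice so as to minimise the total length of the *auxiliary paths* $[\gamma_1,\gamma_j]$ and $[\gamma_1,h_i\gamma_1]$.

The *leg* $(j,i)$ is the geodesic from the *base* $\gamma_j$ to the *tip* $\gamma_jg_iL_i$. Its tip has stabiliser $\gamma_jZ_i\gamma_j^{-1}$. Distinct bases, distinct tips, and first edges of distinct legs lie in distinct $E$-orbits.

For a set $\mathcal I$ of legs, let $E_{\mathcal I}$ be generated by the $h_i$ and the stabilisers of the tips in $\mathcal I$. The $E_{\mathcal I}$-translates of the auxiliary paths and of the legs in $\mathcal I$ form a subtree $T_{\mathcal I}$. Its quotient $\Delta_{\mathcal I}$ is a finite graph of groups with fundamental group $E_{\mathcal I}$.

**Counting.** Assume $|\mathcal I|\le18m+1$. Let $b$ be the first Betti number of $\Delta_{\mathcal I}$, and $r'$ the number of its non-tip vertices with nontrivial group. Killing the tip groups and applying Grushko's theorem gives $b+r'\le r$.

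Call a vertex *special* if it is a base, has nontrivial group, or has valence at least three. The other vertices have valence two. So the special vertices cut the graph into *arcs*, and the images of the legs in $\mathcal I$ and of the auxiliary paths are concatenations of arcs.

If there are $k+|\mathcal I|+r'+w$ special vertices, the number of arcs is
$$\alpha=k+|\mathcal I|+r'+w-1+b.$$
The bases have total valence at least $|\mathcal I|$, so $2\alpha\ge2|\mathcal I|+r'+3w$. Hence $w\le2k+r'+2b-2$. There are thus at most $|\mathcal I|+3m$ arcs, and at most $|\mathcal I|+3m<n-1$ special vertices.

Each leg passes through interior vertices of $n-1$ different types. So each leg $(j,i)\in\mathcal I$ passes through a nonspecial vertex that has a type. The two neighbours in $T_{\mathcal I}$ of a lift of this vertex differ by the letter $\kappa^{\pm i}$. This letter determines $i$ and the direction of travel, and the type determines the position on the leg. These determine the $E_{\mathcal I}$-orbit of the base, and so $j$.

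Therefore the arc through this vertex is traversed once by this leg and by no other leg in $\mathcal I$. Choose one such *private* arc for each leg. At most $3m$ arcs remain; call them *public*.

A leg that is not a single arc begins or ends with a public arc. Different legs use different ends of public arcs in this way, so there are at most $6m$ such legs. Hence at most $9m$ arcs are not whole legs. If $|\mathcal I|=18m+1$, some tip meets none of these arcs. Its leg is then a single private arc ending at a vertex of valence one. Call such a leg *pendant*.

**Adding legs.** Start with $\mathcal I=\emptyset$. As long as some leg outside $\mathcal I$ has its first edge in $T_{\mathcal I}$, add one such leg to $\mathcal I$.

Suppose $|\mathcal I|$ reaches $18m+1$, and take a pendant leg. Its first edge was present before it was added, and no other leg in $\mathcal I$ traverses its arc. So an auxiliary path makes an excursion along this arc to the tip and back.

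The fundamental groupoid of $\Delta_{\mathcal I}$, with the bases as objects, is generated by the auxiliary paths and the loops "leg, element of the tip group, leg reversed". Consider the retraction that kills the pendant tip group. It fixes the loops of the other legs, and deletes these excursions from the auxiliary paths. So the shortened paths and the loops of all legs in $\mathcal I$ still generate the groupoid. This gives an admissible choice of the $\gamma_j$ and $h_i$ of smaller total length, a contradiction.

The process therefore stops with $|\mathcal I|\le18m$. The remaining legs leave $T_{\mathcal I}$ at once, along pairwise inequivalent edges. Attach them to $\Delta_{\mathcal I}$ as pendant arcs, with their tip groups. The resulting graph of groups immerses in that of $A$, so its fundamental group maps isomorphically onto $E$.

Every leg now has an edge that it uses once and that no other leg uses. The full fundamental groupoid is the free product of the vertex groups and the free groupoid on the edges. Replacing each of these edges by its whole leg is a change of basis. In the new graph the legs form $k$ disjoint stars. Extending them to a maximal tree gives the required free decomposition. ∎

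**Proposition 7.2.** *$\Gamma$ cannot be generated by $d$ elements.*

*Proof.* A *diagram* consists of a finite connected bipartite graph $\mathcal Y$ with base vertex $y_0$, a subgroup $E_y\le A$ for each vertex $y$, and an element $t_e\in A$ for each oriented edge $e$. We require:

* $Z_{t_ea}\le E_y$ whenever $e$ leaves $y$;
* for $y\ne y_0$, the group $E_y$ contains the stabilisers of two distinct points.

Put $\gamma_e=t_e\sigma t_{\bar e}^{-1}$. The diagram *represents* the subgroup of $\Gamma$ consisting of the products
$$x_0\gamma_{e_1}x_1\cdots\gamma_{e_\ell}x_\ell,\tag{7.1}$$
where $e_1\cdots e_\ell$ is a closed path at $y_0$ and each $x_i$ lies in $NE_y$ for the corresponding vertex $y$.

Let $r_y$ be the least number of elements that generate $E_y$ together with one suitably chosen point stabiliser from the orbit $E_yt_ea$ for each edge $e$ leaving $y$. The *weight* of the diagram is $b_1(\mathcal Y)+\sum_y r_y$.

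Suppose $\Gamma$ is $d$-generated. Then a diagram of weight at most $d$ represents $\Gamma$, constructed as follows. For a generator in $\Gamma_v$, put its $A$-component into $E_{y_0}$. Any other generator has a reduced form $x_0\sigma x_1\cdots\sigma x_\ell$, with $\ell$ even, $x_i\in\Gamma_v$, and $x_i\notin\Gamma_e$ for $0<i<\ell$. Let $\bar x_i$ be the $A$-component of $x_i$. Attach a cycle $e_1\cdots e_\ell$ at $y_0$, with
$$t_{e_i}=\bar x_{i-1},\qquad t_{\bar e_i}=1\ \ (i<\ell),\qquad t_{\bar e_\ell}=\bar x_\ell^{-1}.$$
Add the required point stabilisers to the vertex groups.

Among diagrams of weight at most $d$ representing $\Gamma$, take one with the fewest edges. It has an edge, since $\Gamma\ne\Gamma_v$. A point stabiliser fixes only one point, so each leaf $y\ne y_0$ has $r_y\ge1$. Every valence is at most $2b_1(\mathcal Y)$ plus the number of leaves. Hence
$$\operatorname{val}(y)+r_y\le2d+1=m$$
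for every $y$, and Lemma 7.1 applies to every $E_y$.

*Case 1: at each vertex $y$, the points $t_ea$ lie in distinct $E_y$-orbits.* If $t_{\bar e_i}^{-1}x_it_{e_{i+1}}\in\Gamma_e$ in (7.1), then $e_{i+1}=\bar e_i$. In that case $\gamma_{e_i}x_i\gamma_{e_{i+1}}$ lies in $t_{e_i}\Gamma_et_{e_i}^{-1}$, and the path can be shortened.

So a shortest expression (7.1) is reduced in the amalgam $\Gamma^*$, and lies in $\Gamma_v$ only if $\ell=0$. Thus $\Gamma_v=NE_{y_0}$, which gives $E_{y_0}=A$. This contradicts Lemma 7.1.

*Case 2: distinct edges $e,e'$ leave $y$, with $t_{e'}a\in E_yt_ea$.* Then $t_{e'}\in E_yt_e$, so we may assume $t_{e'}=t_e$. Let $y_1,y_2$ be the endpoints of $e,e'$. They differ from $y$, since the graph is bipartite. Put $g=t_{\bar e}t_{\bar e'}^{-1}$, so that $\gamma_{e'}=\gamma_eg$. We fold $e'$ onto $e$. By Lemma 7.1, this does not increase $r_y$.

If $y_1=y_2$, delete $e'$ and adjoin $g$ to $E_{y_1}$. The Betti number drops by one, and $r_{y_1}$ grows by at most one. To see the latter, let the chosen points for $\bar e$ and $\bar e'$ be $ht_{\bar e}a$ and $h't_{\bar e'}a$, with $h,h'\in E_{y_1}$. The element $hgh'^{-1}$ can replace both $g$ and the stabiliser of the second point.

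If $y_1\ne y_2$, we may assume $y_2\ne y_0$. Replace $E_{y_2}$ by $gE_{y_2}g^{-1}$, and $t_f$ by $gt_f$ for each edge $f$ leaving $y_2$. This preserves the weight and the represented subgroup, and makes $t_{\bar e'}=t_{\bar e}$. Now identify $e$ with $e'$ and $y_1$ with $y_2$, giving the new vertex the group $\langle E_{y_1},E_{y_2}\rangle$. After conjugating each of the two generating systems inside its own group, both use the point $t_{\bar e}a$ for the folded edge. So the new vertex has $r\le r_{y_1}+r_{y_2}$, and the Betti number is unchanged.

In both situations we obtain a diagram of weight at most $d$ that represents $\Gamma$ and has fewer edges. This is a contradiction. ∎

Since $H\le\Gamma$, Propositions 5.1, 6.1 and 7.2 prove the Theorem.
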